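\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Face}{Face}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
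\numberwithin{equation}{section}

\title[When Min equals Max]{When Min Equals Max:\\ Unique Operator Space Structures\\ and Rational Dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A20, 46L07, 46A55; Secondary 47A13, 47A25, 47L25, 32D15}

\begin{document}

\begin{abstract}
We determine all Banach spaces that have only one operator space structure, solving a problem which goes back to Paulsen (1992). In the real case only the line qualifies. In the complex case there is, besides the line, exactly a one-parameter family of planes, joining the classical examples $\ell^1_2$ and $\ell^\infty_2$. We then treat the nonlinear form of the question, the rational dilation problem. Rational dilation fails on every compact set with interior in $\bC^d$ for $d\ge 3$, and the disc and bidisc are the only Banach balls on which it holds. On the other hand, the maximal noncommutative convex set over any planar convex body yields a domain in $\bC^2$ on which it does hold. As an application, a surface in the tridisc can have the norm preserving extension property without being a retract.
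\end{abstract}
\maketitle

\section{Introduction}

A compact convex set $K$ is in general the first level of many noncommutative (nc) convex sets. There is a smallest one, $\Min(K)$, and a largest, $\Max(K)$, and in finite dimensions they agree only for a simplex \cite{FNT,PSS}. Blecher and McClure \cite[Section 6]{BM} develop both constructions over the real field, show that they commute with complexification, and note how seldom they coincide. There are older versions for a Banach space $E$, which has a smallest and a largest operator space structure, $\Min(E)$ and $\Max(E)$ \cite{BP}. Their matrix unit balls are nc convex sets with the same first level. They are equal precisely when every contractive linear map on $E$, viewed as a space of continuous functions, is completely contractive.

Paulsen \cite{P1,P2} asked for which $E$ this happens. He showed that it does for the complex planes $\ell^1_2$ and $\ell^\infty_2$, and that it does not in dimension five or more. The latter bound was later lowered to three (see \cite[Exercise 3.7]{Pi}). This left the question of whether there are further two dimensional examples. See \cite{AFJS,BaM,MPV} for necessary conditions and partial results. Sharma \cite{Sh} found that the real $\ell^1_2$ is not an example.

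The motive in \cite{P1} was a nonlinear form of the same question. One says that \emph{rational dilation holds} on a compact set $X\subset\bC^d$ if every contractive unital representation of the rational function algebra $R(X)$ is completely contractive. Equivalently, every such representation has a normal boundary dilation \cite{Ar}. In the plane this holds for the disc (Sz.-Nagy) and the annulus \cite{Ag}, and fails for triply connected domains \cite{AHR,DM}. In several variables the standard positive examples are the bidisc \cite{An} and the symmetrized bidisc \cite{AY}, and it fails for the tridisc \cite{Par}. Other domains have mostly been studied one at a time. For the tetrablock, for instance, a proposed counterexample \cite{Pal} turned out to be inconclusive \cite{BS}.

Our results are the following.

\smallskip
1)\ A complex Banach space of dimension at least two has a unique operator space structure if and only if it is isometric to $E_1=\ell^\infty_2$ or to one of the planes $E_\kappa$, $-1\le\kappa<1$, with norm
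\[
\|(a,b)\|=\max\{|a+bz| : |z|=1,\ \re z\ge\kappa\}.
\]
These are pairwise nonisometric, and $E_{-1}=\ell^1_2$. No real space of dimension at least two has a unique structure (Theorem \ref{main}).

\smallskip
2)\ Rational dilation fails on \emph{every} compact set with nonempty interior in $\bC^d$, $d\ge3$ (Theorem \ref{three}). This covers the tetrablock, the pentablock and the symmetrized polydiscs.

\smallskip
3)\ Rational dilation holds on the closed unit ball of a norm on $\bC^d$ only if that ball is linearly equivalent to the disc or the bidisc (Theorem \ref{balls}). This is a converse to the theorems of Sz.-Nagy and And\^o.

\smallskip
4)\ For every compact convex $K\subset\bC$ with interior, rational dilation holds on
\[
X_K=\{(\beta+\bar\beta p,\,p):\beta\in K,\ |p|\le1\}\subset\bC^2,
\]
and the contractive representations are described by $\Max(K)$ (Theorem \ref{dil}). The interiors of two such sets are biholomorphic only if the convex sets are projectively equivalent (Proposition \ref{ineq}). So there is an infinite dimensional family of domains with an And\^o theorem. The symmetrized bidisc is the case that $K$ is a disc.

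\smallskip
5)\ Every bounded holomorphic function on the surface
\[
\{z\in\bD^3: z_1+z_2+z_3=z_1z_2+z_2z_3+z_3z_1\}
\]
extends to $\bD^3$ with the same norm, although this surface is not a retract (Theorem \ref{ext} and Example \ref{KZex}). The problem of describing such sets goes back to Rudin \cite{Ru}. In the bidisc, relatively polynomially convex sets with this property are retracts \cite{AM2}, and \cite{KM} has partial results of the same kind for the tridisc. The surface was singled out by Kosi\'nski and Zwonek \cite{KZ}, who showed that it inherits the Carath\'eodory metric of the tridisc.

\smallskip
Section \ref{prelim} fixes notation. Section \ref{high} disposes of dimension three and above, and of the real case. Section \ref{planes} contains the classification of complex planes, and Section \ref{secballs} applies it to balls. Section \ref{secK} treats the sets $X_K$, and may be read independently of Sections \ref{high}--\ref{secballs}.

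\section{Preliminaries}\label{prelim}

\subsection{Min and Max}
We write $B_E$ for the closed unit ball of a real or complex Banach space $E$, and $|\cdot|$ for the Euclidean norm. For an operator $A$ we put $\re A=\frac12(A+A^*)$. For $x\in M_n(E)$,
\[
\|x\|_{\min}=\sup_{f\in B_{E^*}}\|f^{(n)}(x)\|,\qquad
\|x\|_{\max}=\sup_u\|u^{(n)}(x)\|,
\]
where $u$ runs over the contractions from $E$ into matrix algebras. Every operator space structure on $E$ lies between these two, and a subspace of $C(X)$ carries the first. If $E$ is finite dimensional, a contraction $E\to M_m$ is the same as an element of the unit ball of $M_m(\Min(E^*))$. The condition $\Min(E)=\Max(E)$ is therefore symmetric in $E$ and $E^*$.

We use Paulsen's description of the maximal norm \cite{P2}. A matrix
\begin{equation}\label{fact}
x=\alpha\,\diag(x_1,\dots,x_N)\,\beta,\qquad x_k\in B_E,
\end{equation}
with $\alpha,\beta$ scalar contractions, has $\|x\|_{\max}\le1$. Conversely, every $x$ with $\|x\|_{\max}<1$ has this form.

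For a compact convex $K\subset\bC=\bR^2$, the complex nc convex set $\Max(K)$ consists of the operators with numerical range in $K$. It is the complexification of the real nc convex set of pairs of symmetric operators with joint numerical range in $K$ \cite[Section 6]{BM}.

\subsection{Rational dilation}
For compact $X\subset\bC^d$, let $P(X)$ and $R(X)$ be the uniform closures of the polynomials and of the rational functions without poles on $X$. If $X$ is polynomially convex, then $P(X)$ contains every function holomorphic near $X$ (Oka--Weil). Our positive results concern polynomially convex sets. Our counterexamples are of the following type, which comes from \cite{Par,P1}.

\begin{lemma}\label{parrott}
Let $q\in\Int X$, let $\fm=\{f\in R(X):f(q)=0\}$, and let $u(f)=\sum_j\partial_jf(q)A_j$ for some rectangular matrices $A_j$. If $u$ is contractive on $\fm$, then
\[
\pi(f)=\begin{bmatrix}f(q)I&0\\u(f)&f(q)I\end{bmatrix}
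\]
is a contractive unital homomorphism on $R(X)$. Its completely bounded norm is at least that of $u$ on $\Min(\fm)$.
\end{lemma}

\begin{proof}
Only contractivity needs proof. If $\|f\|<1$, take an automorphism $\phi$ of $\bD$ with $g=\phi\circ f\in\fm$. Then $\|\pi(g)\|=\|u(g)\|\le1$. So $\pi(f)=\phi^{-1}(\pi(g))$ is a contraction by von Neumann's inequality.
\end{proof}

\section{Higher Dimensions and the Real Case}\label{high}

The linear algebra in this section is essentially that of the known bound for Banach spaces (cf.\ \cite{P1}, \cite[Chapter 3]{Pi}). The additional point is that the entries of the map $u$ below may be taken from any prescribed subspace of the dual.

\begin{prop}\label{john}
Let $Z$ be a Banach space and $Y\subset Z^*$ a subspace.
\begin{enumerate}
\item If $\dim Y=3$, there is a contraction $u:\Min(Z)\to M_3$ with entries in $Y$ and $\|u\|_{\rm cb}\ge2/\sqrt3$.
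\item If $Z$ is real and $\dim Y=2$, there is a contraction $u:\Min(Z)\to M_2(\bR)$ with entries in $Y$ and $\|u\|_{\rm cb}\ge\sqrt2$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $n=\dim Y$. John's theorem \cite[\S15]{TJ} gives a basis $d_1,\dots,d_n$ of $Y$ with $\|\sum t_id_i\|\le|t|$, unit vectors $\xi_k\in Y^*$, and numbers $c_k>0$, such that
\[
\sum_kc_k=n,\qquad \sum_kc_k\,\xi_k(d_i)\overline{\xi_k(d_j)}=\delta_{ij}.
\]
Given $\eps>0$, each $\xi_k$ is evaluation at some $g_k\in Z$ with $\|g_k\|\le1+\eps$. Put $z_j=\sum_kc_k\overline{\xi_k(d_j)}g_k$. Then $d_i(z_j)=\delta_{ij}$, and by Cauchy--Schwarz,
\[
\Big\|\sum_jt_jz_j\Big\|\le(1+\eps)\sum_kc_k\Big|\sum_jt_j\overline{\xi_k(d_j)}\Big|\le(1+\eps)\sqrt n\,|t|.
\]

In both cases there are $W_1,\dots,W_n\in M_n$ such that $\|\sum t_iW_i\|\le|t|$ and $\sum W_i\otimes W_i$ has the eigenvector $\sum e_j\otimes e_j$ with eigenvalue $2$. In (1) take $W_iy=e_i\times y$ and use Lagrange's identity. In (2) take the identity and the rotation by $\pi/2$. Then $u(z)=\sum d_i(z)W_i$ is a contraction. The matrix $x=\sum W_j\otimes z_j$ satisfies $\|x\|_{\min}\le(1+\eps)\sqrt n$ and $\|u^{(n)}(x)\|\ge2$.
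\end{proof}

\begin{cor}\label{dim}
If $\Min(E)=\Max(E)$, then $\dim E\le2$ in the complex case and $\dim E\le1$ in the real case.
\end{cor}

\begin{theorem}\label{three}
Let $X\subset\bC^d$ be compact with nonempty interior, where $d\ge3$. Then there is a contractive unital homomorphism $R(X)\to M_6$ with completely bounded norm at least $2/\sqrt3$. In particular rational dilation fails on $X$.
\end{theorem}

\begin{proof}
Take $q\in\Int X$. Apply Proposition \ref{john} with $Z=\fm$ and with $Y$ the span of the functionals $f\mapsto\partial_jf(q)$, $j=1,2,3$. These are bounded by Cauchy's estimates. Now use Lemma \ref{parrott}.
\end{proof}

\section{Max and Min for Complex Planes}\label{planes}

Let $\Gamma_\kappa=\{z\in\bT:\re z\ge\kappa\}$. Thus $E_\kappa=\Span\{1,z\}\subset C(\Gamma_\kappa)$ for $-1\le\kappa<1$, and $E_1=\ell^\infty_2$.

\begin{theorem}\label{main}
Let $E$ be a real or complex Banach space of dimension at least two. Then $\Min(E)=\Max(E)$ if and only if $E$ is complex and isometric to $E_\kappa$ for some $\kappa\in[-1,1]$. The number $\kappa$ is unique, and $E_\kappa^*\cong E_{-\kappa}$.
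\end{theorem}

\subsection{The examples}
We need a theorem of Choi and Li \cite{CL}: a contraction $Z\in M_n(\bC)$ with $\re Z\le\kappa$ has a unitary dilation $U\in M_{2n}(\bC)$ with $\re U\le\kappa$.

\begin{prop}\label{suff}
For $\kappa\in[-1,1]$ we have $\Min(E_\kappa)=\Max(E_\kappa)$ and $E_\kappa^*\cong E_{-\kappa}$. The spaces $E_\kappa$ are pairwise nonisometric.
\end{prop}

\begin{proof}
The cases $\kappa=\pm1$ are in \cite{P1}, so let $\kappa=\cos2\tau$ with $0<\tau<\pi/2$. Putting $z=e^{2it}$ and multiplying by $e^{-it}$, we identify $E_\kappa$ with the span in $C[-\tau,\tau]$ of
\[
\lambda(t)=\frac{\sin(\tau+t)}{\sin2\tau},\qquad\mu(t)=\frac{\sin(\tau-t)}{\sin2\tau}.
\]
Since $e^{it}=\lambda e^{i\tau}+\mu e^{-i\tau}$, we have $\lambda^2+2\kappa\lambda\mu+\mu^2=1$. Also $\lambda/\mu$ takes every value in $[0,\infty)$. Hence $x=A\otimes\lambda+B\otimes\mu\in M_n(E_\kappa)$ has $\|x\|_{\min}\le1$ if and only if
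\[
Q(r)=(r^2+2\kappa r+1)I-(rA+B)^*(rA+B)\ge0,\qquad r\ge0.
\]
In particular, for $\zeta\in\bT$,
\begin{equation}\label{zeta}
\|\lambda+\zeta\mu\|\le1\iff\re\zeta\le\kappa.
\end{equation}

Suppose that $\|x\|_{\min}\le1$. By the matrix Fej\'er--Riesz theorem on the line \cite[Chapter 6]{RR}, $Q(y^2)=N(y)^*N(y)$ for real $y$, where $N(y)=N_0+N_1y+N_2y^2$ and $N_j\in M_n$. Comparing even coefficients gives
\begin{gather*}
I-B^*B=N_0^*N_0,\qquad I-A^*A=N_2^*N_2,\\
2\kappa I-2\re A^*B=2\re N_2^*N_0+N_1^*N_1.
\end{gather*}
So $V=\left[\begin{smallmatrix}A\\N_2\end{smallmatrix}\right]$ and $W=\left[\begin{smallmatrix}B\\N_0\end{smallmatrix}\right]$ are isometries with $\re V^*W\le\kappa$. By the Choi--Li theorem, $V^*W=J^*UJ$ for an isometry $J$ and a unitary matrix $U$ with $\re U\le\kappa$. Then $\|V\xi+W\eta\|=\|J\xi+UJ\eta\|$ for all $\xi,\eta$. Hence there is a contraction $C$ with $CJ=A$ and $CUJ=B$, that is,
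\[
x=C\,(I\otimes\lambda+U\otimes\mu)\,J.
\]
Diagonalizing $U$ and using \eqref{zeta} puts $x$ in the form \eqref{fact}. Thus $\|x\|_{\max}\le1$.

For $n=1$ this shows that $B_{E_\kappa}$ is the absolutely convex hull of the vectors $\lambda+\zeta\mu$ with $\zeta\in-\Gamma_{-\kappa}$. So $E_\kappa^*\cong E_{-\kappa}$.

The extreme points of the dual ball are the unimodular multiples of the evaluations $\delta_t$, $|t|\le\tau$, since $\cos(\cdot-t)$ exposes $\delta_t$. Modulo $\bT$ they form an arc, while for $\kappa=-1$ and $\kappa=1$ they form a circle and two points. An isometry must preserve the pair of end points $\delta_{\pm\tau}$, up to unimodular factors. By \eqref{zeta}, the set of $\zeta\in\bT$ with $\|\delta_\tau+\bar\zeta\delta_{-\tau}\|=2$ is $\{\re\zeta\le\kappa\}$. Its length determines $\kappa$.
\end{proof}

{\bf Remark.} The space $E_\kappa$ above is the complexification of $\Min(Y)$, where $Y$ is the real span of $\lambda$ and $\mu$. The unit ball of $Y$ is the convex hull of the unit disc and the points $(0,\pm\csc\tau)$. By Corollary \ref{dim}, uniqueness appears only after complexifying.

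\subsection{Pairs of exposed points}
A unit vector $x$ is \emph{exposed} by $f\in B_{E^*}$ if $x$ is the only point of $B_E$ at which $f=1$. The next lemma is the key to the converse. It comes from perturbing the direct sum $x\oplus y$.

\begin{lemma}\label{key}
Let $E$ be a finite dimensional complex space with $\Min(E)=\Max(E)$, and let $x,y$ be linearly independent exposed points of $B_E$. If $v\in E$ satisfies
\begin{equation}\label{ineqv}
|h(x)|^2+|h(y)|^2+|h(v)|^2\le2,\qquad h\in B_{E^*},
\end{equation}
then $v=0$.
\end{lemma}

\begin{proof}
A scalar matrix $\left[\begin{smallmatrix}p&q\\0&r\end{smallmatrix}\right]$ with $|p|^2,|r|^2\le R$ has norm at most $\sqrt R$ if $R|q|^2\le(R-|p|^2)(R-|r|^2)$. For $R=1+2\eps^2\le2$ and $h\in B_{E^*}$ we have
\[
(R-|h(x)|^2)(R-|h(y)|^2)\ge2\eps^2\big(2-|h(x)|^2-|h(y)|^2\big)\ge R\,|h(\eps v)|^2.
\]
So with $\rho=1-\eps^2$, the matrix $\rho\left[\begin{smallmatrix}x&\eps v\\0&y\end{smallmatrix}\right]$ has norm less than $1$, and it has a factorization \eqref{fact}. Let $a,b$ be the rows of $\alpha$ and $c,d$ the rows of $\beta^*$. Writing $[\xi,\eta]=\sum_k\xi_k\bar\eta_kx_k$, we have
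\[
[a,c]=\rho x,\qquad[a,d]=\rho\eps v,\qquad[b,c]=0,\qquad[b,d]=\rho y.
\]
We let $\eps\to0$. The vectors $a,b,c,d$ have norm at least $\rho$. Since $I-\alpha\alpha^*\geq 0$ and $I-\beta^*\beta\geq 0$, it follows that
\begin{equation}\label{orth}
\ip ab=O(\eps^2),\qquad\ip cd=O(\eps^2).
\end{equation}

Let $f$ and $g$ expose $x$ and $y$. By compactness there is $\gamma<1$ such that no $w\in B_E$ has both $|f(w)|>\gamma$ and $|g(w)|>\gamma$. The index sets
\[
\mathcal I=\{k:|f(x_k)|>\gamma\},\qquad\mathcal J=\{k:|g(x_k)|>\gamma\}
\]
are then disjoint. Multiplying $x_k,c_k,d_k$ by a common unimodular number, we may assume that $f(x_k)>0$ on $\mathcal I$ and $g(x_k)>0$ on $\mathcal J$. Now
\[
\sum_k|c_k-f(x_k)a_k|^2+\sum_k(1-|f(x_k)|^2)|a_k|^2=|a|^2+|c|^2-2\rho\le2\eps^2.
\]
Hence the parts of $a$ and $c$ outside $\mathcal I$ have norm $O(\eps)$, and $|a-c|=O(\eps)$. Moreover
\[
\sum_{k\in\mathcal I}|a_k|^2\|x_k-x\|^2=o(1).
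\]
Indeed, by compactness, for each $\eta>0$ there is $C$ with $\|w-x\|^2\le\eta+C(1-f(w)^2)$ whenever $w\in B_E$ and $f(w)\ge0$. The same statements hold with $b,d,\mathcal J,y$ in place of $a,c,\mathcal I,x$.

Indices outside $\mathcal I\cup\mathcal J$ contribute $O(\eps^2)$ to each bracket. Using subscripts for partial inner products, Cauchy--Schwarz now gives
\begin{align*}
\rho\eps v=[a,d]&=\ip cd_{\mathcal I}\,x+\ip ab_{\mathcal J}\,y+o(\eps),\\
0=[b,c]&=\ip ba_{\mathcal I}\,x+\ip dc_{\mathcal J}\,y+o(\eps).
\end{align*}
As $x$ and $y$ are independent, the second line shows that $\ip ab_{\mathcal I}$ and $\ip cd_{\mathcal J}$ are $o(\eps)$. By \eqref{orth}, so are $\ip ab_{\mathcal J}$ and $\ip cd_{\mathcal I}$. The first line then gives $v=0$.
\end{proof}

For the rest of this section $E$ is a complex plane with $\Min(E)=\Max(E)$. For unit vectors $x\in E$ and $f\in E^*$ put
\[
\Face(f)=\{w\in B_E:f(w)=1\},\qquad\Face(x)=\{h\in B_{E^*}:h(x)=1\}.
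\]
Each is a convex subset of a complex affine line, and interiors and boundaries are taken in that line. Say that $f$ \emph{touches} $x$ if $|f(x)|=1$. Call independent exposed points $x,y$ \emph{$f$-adjacent} if $f$ touches both, and the segment from $x/f(x)$ to $y/f(y)$ lies in the boundary of $\Face(f)$. Modulo $\bT$, a given exposed point is $f$-adjacent to at most two others, because $\Face(f)$ is a planar convex set.

\begin{lemma}\label{adj}
Any two independent exposed points $x,y$ are touched by a common functional $f$. If $f$ is unique modulo $\bT$, then $x$ and $y$ are $f$-adjacent.
\end{lemma}

\begin{proof}
If there were no such $f$, every small $v$ would satisfy \eqref{ineqv}. Suppose that $f$ is unique, that $f(x)=f(y)=1$, and that $x,y$ are not $f$-adjacent. Then $m=\frac12(x+y)$ is interior to $\Face(f)$. So with $v=y-x$ there is $r>0$ such that $|h(m)|+r|h(v)|\le1$ for all $h\in B_{E^*}$. If $|h(v)|\le r$, then
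\begin{align*}
|h(x)|^2+|h(y)|^2+|h(v)|^2&=2|h(m)|^2+\tfrac32|h(v)|^2\\
&\le2-2r|h(v)|+\tfrac32|h(v)|^2\le2.
\end{align*}
On the compact set where $|h(v)|\ge r$ we have $|h(x)|^2+|h(y)|^2<2$, since $f(v)=0$. Thus a small multiple of $v$ satisfies \eqref{ineqv}, contradicting Lemma \ref{key}.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{dim} and Proposition \ref{suff}, it suffices to show that our plane $E$, or its dual, is some $E_\kappa$. Throughout, points and functionals are counted modulo $\bT$. Note that if $\Face(x)$ contains distinct points $f,g$, then $\frac12(f+g)$ exposes $x$. The same holds in the dual.

\smallskip
\emph{Step 1: one of $B_E$, $B_{E^*}$ has uncountably many exposed points.}
Suppose not. In the Riemann sphere $\bP(E)$ of complex lines, let $N$ be the countable set given by the exposed points. For exposed $f\in B_{E^*}$ consider the closed set $C_f=\{[x]:|f(x)|=\|x\|\}$. If the unit vector $x$ is not exposed, then $\Face(x)$ is a single point $f$. Also $\Face(f)\ne\{x\}$, so $f$ is exposed. Hence each point of $\bP(E)\setminus N$ lies in exactly one of the countably many sets $C_f$.

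Any two such points are joined by a circular arc missing $N$. By Sierpi\'nski's theorem, an arc has no nontrivial partition into countably many closed sets. So a single $C_f$ contains the dense set $\bP(E)\setminus N$. This is absurd, since $\ker f\ne0$.

Passing to the dual if necessary, we assume that $B_E$ has uncountably many exposed points.

\smallskip
\emph{Step 2: there are independent $f,g$ which touch every exposed point of $B_E$.}
If $x,y$ are independent unit vectors, then $h\mapsto h(y)$ is affine and one-to-one on $\Face(x)$. So only extreme points of $\Face(x)$ can touch $y$. In particular the interiors of the sets $\Face(x)$ give disjoint open subsets of $\bP(E^*)$, and only countably many of them are nonempty. Thus the set $\mathcal S$ of exposed $x$ for which $\Face(x)$ is a point or a segment is infinite.

Fix $x\in\mathcal S$ and write $\Face(x)=[f,g]$, where possibly $f=g$. Only $f$ and $g$ can touch both $x$ and another exposed point. At most four exposed points are $f$- or $g$-adjacent to $x$. By Lemma \ref{adj}, $f\ne g$, and both touch all exposed points with at most four exceptions.

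Now $f$ and $g$ are extreme in $B_{E^*}$. So for infinitely many $x'\in\mathcal S$, the end points of $\Face(x')$ are multiples of $f$ and $g$. Suppose that an exposed point $y$ is not touched by $g$, say. Then $f$ is the only functional that can touch both $y$ and such an $x'$. By Lemma \ref{adj}, all these $x'$ are $f$-adjacent to $y$. This is impossible.

\smallskip
\emph{Step 3: conclusion.}
By Straszewicz's theorem $B_E$ is the closed convex hull of its exposed points. Hence
\[
\|af+bg\|=\max_{z\in\Gamma}|a+bz|,
\]
where $\Gamma\subset\bT$ is the closure of the infinite set $\{g(y)/f(y):y\text{ exposed}\}$. So $E^*=\Span\{1,z\}\subset C(\Gamma)$. After a rotation, $\Gamma=\Gamma_\kappa$ for some $\kappa$, unless $\bT\setminus\Gamma$ has two distinct components $I_1,I_2$.

Suppose that it does. Choose real trigonometric polynomials $q_j\le1$ of degree one, with $q_j$ vanishing at the two end points of $I_j$ and positive off its closure. By Fej\'er--Riesz, $1-q_j=|\phi_j|^2$ with $\phi_j\in\Span\{1,z\}$. Each $\phi_j$ is a unit vector of $E^*$ touched by two independent evaluations, so it is exposed.

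Since $\Gamma$ is infinite, $I_1$ and $I_2$ share at most one end point. So $\phi_1,\phi_2$ are independent. Let $z_0$ be the shared end point if there is one, in which case it is isolated in $\Gamma$. Otherwise let $z_0=0$. In either case $q_1+q_2$ has a positive lower bound on $\Gamma\setminus\{z_0\}$. Thus $v=\eps(z-z_0)$ satisfies $|\phi_1|^2+|\phi_2|^2+|v|^2\le2$ on $\Gamma$ for small $\eps>0$. By convexity this inequality holds on the whole unit ball of $E^{**}$. That contradicts Lemma \ref{key} for $E^*$.
\end{proof}

\section{Rational Dilation on Balls}\label{secballs}

By Theorem \ref{main}, the balls of the spaces $E_\kappa$ are the only ones in $\bC^2$ that pass Paulsen's test at the origin. To deal with them we move the base point to the boundary, using the familiar comparison with the Euclidean ball (cf.\ \cite{Gr}).

\begin{prop}\label{spc}
Let $X\subset\bC^2$ be a convex body whose boundary is $C^2$ and strongly pseudoconvex near some point $q$. Then rational dilation fails on $X$.
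\end{prop}

\begin{proof}
The Taylor expansion of a defining function gives polynomials $w,z$, which are local coordinates centered at $q$, such that near $q$ the set $X$ is described by
\begin{equation}\label{local}
\re w\ge|z|^2+o(|w|+|z|^2).
\end{equation}
For a small open ball $U$ about $q$, the curve $w=0$ meets $X\cap\overline U$ only at $q$. Let $\Omega$ be a convex open neighborhood of $X$ missing $\{w=0\}\cap\partial U$. Then $\{w=0\}\cap U\cap\Omega$ is a divisor in $\Omega$. The second Cousin problem is solvable on convex domains \cite[Section 5.5]{Ho}, so this is the divisor of a holomorphic function $\tilde w$ on $\Omega$. We normalize so that $\tilde w/w=1$ at $q$. Replacing $w$ by $\tilde w$ preserves \eqref{local}, and now $w$ vanishes on $X$ only at $q$.

For $\delta>0$ put
\[
\Psi_\delta=\Big(\frac{\delta-w}{\delta+w},\ \frac{2\sqrt\delta\,z}{\delta+w}\Big),\qquad\text{so that}\qquad
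1-|\Psi_\delta|^2=\frac{4\delta(\re w-|z|^2)}{|\delta+w|^2}.
\]
Let $0<\eps<1$. On a neighborhood of $q$ in $X$ we have $\re w-|z|^2\ge-\eps|w|$. There $\delta+w\neq0$ and $|\delta+w|^2\ge2(1-\eps)\delta|w|$, so $|\Psi_\delta|^2\le1+2\eps/(1-\eps)$. On the rest of $X$, $\Psi_\delta\to(-1,0)$ uniformly as $\delta\to0$. Hence for small $\delta$ the entries of $\Psi_\delta$ lie in $R(X)$, and $\limsup_{\delta\to0}\sup_X|\Psi_\delta|\le1$.

A right inverse $\iota_\delta$ of $\Psi_\delta$ is given in the local coordinates by
\[
w=\delta\,\frac{1-\zeta_1}{1+\zeta_1},\qquad z=\frac{\sqrt\delta\,\zeta_2}{1+\zeta_1}.
\]
Here $\re w-|z|^2=\delta(1-|\zeta|^2)/|1+\zeta_1|^2$. Fix $r$ with $1/\sqrt2<r<1$. By \eqref{local}, $\iota_\delta$ maps $\{|\zeta|\le r\}$ into $\Int X$ for small $\delta$. By the Schwarz lemma, the column $u(f)=r\nabla(f\circ\iota_\delta)(0)$ is contractive on the functions vanishing at $\iota_\delta(0)$. Applied entrywise to the column $\Psi_\delta$, it gives a vector of norm $r\sqrt2>1$. Lemma \ref{parrott} completes the proof.
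\end{proof}

\begin{theorem}\label{balls}
Let $E$ be a nonzero finite dimensional complex normed space. Rational dilation holds on $B_E$ if and only if $E$ is isometric to $\bC$ or $\ell^\infty_2$.
\end{theorem}

\begin{proof}
One direction is given by the theorems of Sz.-Nagy and And\^o. Conversely, suppose that rational dilation holds. If $v:E^*\to M_n$ is a contraction, then $u(f)=v(df(0))$ is contractive on the functions vanishing at $0$, by the Schwarz lemma. By Lemma \ref{parrott} it is completely contractive, and so is its restriction $v$ to the linear functions. Thus $\Min(E^*)=\Max(E^*)$; this step is due to Paulsen \cite{P1}.

By Theorem \ref{main}, either $\dim E=1$ or $E\cong E_\kappa$. If $\kappa<1$, the norm of $E_\kappa$ equals $|a|+|b|$ near $(\frac12,\frac12)$. There $(a,b)\mapsto(\sqrt a,\sqrt b)$ identifies $B_E$ locally with the Euclidean ball, contradicting Proposition \ref{spc}.
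\end{proof}

\section{Domains Associated with Max$(K)$}\label{secK}

\subsection{The dilation theorem}
Let $K\subset\bC$ be compact and convex with nonempty interior, and let $X_K$ be as in the introduction. If $|p|<1$, then $s=\beta+\bar\beta p$ has the unique solution $\beta=(s-\bar sp)/(1-|p|^2)$. So the interior of $X_K$ is the domain
\[
G_K=\{(\beta+\bar\beta p,p):\beta\in\Int K,\ |p|<1\}.
\]
The complex affine map $(s,p)\mapsto(s-\beta_0-\bar\beta_0p,p)$ takes $X_K$ onto $X_{K-\beta_0}$. We may therefore assume that $0\in\Int K$. Put
\[
K^\circ=\{w\in\bC:2\re(w\beta)\le1\text{ for all }\beta\in K\},\qquad
\Phi_w(s,p)=\frac{p-\bar ws}{1-ws}.
\]
For any operators $S,P$ we have
\begin{multline}\label{id}
(I-wS)^*(I-wS)-(P-\bar wS)^*(P-\bar wS)\\=I-P^*P-2\re\big(w(S-S^*P)\big).
\end{multline}
For scalars with $s=\beta+\bar\beta p$, the right side is $(1-|p|^2)(1-2\re(w\beta))$. In particular $|\Phi_w|<1$ on $G_K$ for all $w\in K^\circ$.

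\begin{lemma}\label{pc}
A point $(s,p)$ lies in $X_K$ if and only if $ws\ne1$ and $|\Phi_w(s,p)|\le1$ for all $w\in\Int K^\circ$. For such $w$ we have $(1-ws)^{-1}\in P(X_K)$. Hence $X_K$ is polynomially convex.
\end{lemma}

\begin{proof}
Let $(s,p)\in X_K$ and $w\in\Int K^\circ$. Then $|w\bar\beta p|\le|w\beta|<|1-w\beta|$, so $ws\ne1$. By \eqref{id}, $|\Phi_w(s,p)|\le1$. Replacing $w$ by $tw$ for $0<t\le1$ shows that $ws$ omits the ray $[1,\infty)$ on $X_K$. So $(1-ws)^{-1}\in P(X_K)$ by Runge's theorem.

Conversely, suppose that $(s,p)$ satisfies the conditions. Taking $w=0$ gives $|p|\le1$. If $|p|<1$, then \eqref{id} and the bipolar theorem give $\beta\in K$. If $|p|=1$, then \eqref{id} for small $w$ gives $s=\bar sp$. When $s=0$ take $\beta=0$. Otherwise $1/s\notin\Int K^\circ$, so some $\beta\in K$ has $2\re(\beta/s)=1$. Then $\beta+\bar\beta p=\beta+\bar\beta s/\bar s=s$.
\end{proof}

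When $K$ is the unit disc the next theorem is due to Agler and Young \cite{AY}. We use the explicit dilation found in that case by Bhattacharyya, Pal and Shyam Roy \cite{BPS}. The point is that their construction needs no symmetry of $K$, once the functions $\Phi_w$ are available.

\begin{theorem}\label{dil}
For commuting $S,P\in B(H)$ the following are equivalent:
\begin{enumerate}
\item $\|f(S,P)\|\le\sup_{X_K}|f|$ for all polynomials $f$.
\item For all $w\in\Int K^\circ$, the operator $I-wS$ is invertible and $\|\Phi_w(S,P)\|\le1$.
\item $I-wS$ is invertible for all $w\in\Int K^\circ$, $\|P\|\le1$, and $S-S^*P=DFD$. Here $D=(I-P^*P)^{1/2}$, and $F\in\Max(K)$ acts on the closure $\cD$ of the range of $D$.
\item There is a commuting normal pair $N$ on a space containing $H$, with joint spectrum in $X_K\cap\{|p|=1\}$, such that $f(S,P)$ is the compression of $f(N)$ for all polynomials $f$.
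\end{enumerate}
Consequently rational dilation holds on $X_K$.
\end{theorem}

\begin{proof}
Clearly (4) implies (1), and (1) implies (2) by Lemma \ref{pc}.

Assume (2). Then the right side of \eqref{id} is positive for all $w\in K^\circ$. So $\|P\|\le1$, and by the bipolar theorem
\[
\ip{(S-S^*P)x}{x}\in\|Dx\|^2K,\qquad x\in H.
\]
Since $K$ is bounded, polarization gives $|\ip{(S-S^*P)x}{y}|\le C\|Dx\|\|Dy\|$ for some $C$. This yields $F$, with numerical range in $K$. So (3) holds.

Assume (3). We have $D(FD+F^*DP)=(S-S^*P)+(S^*-P^*S)P=D^2S$. As $D$ is one-to-one on $\cD$,
\begin{equation}\label{fund}
DS=FD+F^*DP.
\end{equation}
On $H\oplus H^2(\cD)$ define
\[
V(x,g)=(Px,\ Dx+zg),\qquad T(x,g)=(Sx,\ F^*Dx+(F+zF^*)g).
\]
Then $V$ is an isometry, $TV=VT$ by \eqref{fund}, and $f(T,V)$ compresses to $f(S,P)$. Moreover
\begin{align*}
\ip{V(x,g)}{T(y,k)}&=\ip{(S^*P+DFD)x}{y}+\ip{F^*Dx+(F+zF^*)g}{k}\\
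&=\ip{T(x,g)}{(y,k)}.
\end{align*}
Let $w\in\Int K^\circ$. For $|z|\le1$ the numerical range of $I-w(F+zF^*)$ lies in the compact set $\{1-ws:(s,p)\in X_K\}$, which misses $0$. So this function has a bounded holomorphic inverse. Since $T$ is triangular, $I-wT$ is invertible.

Let $\hat V$ be the minimal unitary extension of $V$. An operator $A$ commuting with $V$ extends, by $\hat A\hat V^{-n}\xi=\hat V^{-n}A\xi$, to one commuting with $\hat V$. The map $A\mapsto\hat A$ is a unital homomorphism, so $I-w\hat T$ is invertible. The last displayed identity passes to the extensions and reads $\hat T^*\hat V=\hat T$. Thus $\hat T$ is normal. Each point $(s,p)$ of the joint spectrum of $(\hat T,\hat V)$ has $|p|=1$, $s=\bar sp$, and $ws\ne1$ for $w\in\Int K^\circ$. By \eqref{id} and Lemma \ref{pc} it lies in $X_K$. This proves (4).

The final assertion follows because $R(X_K)=P(X_K)$.
\end{proof}

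{\bf Remark.} If $S$ and $P$ are complexifications of operators on a real Hilbert space, then so are $F,T,V,\hat T,\hat V$. So real pairs have real dilations.

\subsection{Bounded holomorphic functions}
For matrices the theorem extends from polynomials to $H^\infty(G_K)$. The argument follows the use of distinguished varieties in \cite{AM3,PaS}.

\begin{lemma}\label{hinf}
Let $S,P$ be commuting matrices with joint spectrum in $G_K$, such that $\|\Phi_w(S,P)\|\le1$ for every extreme point $w$ of $K^\circ$. Then $\|f(S,P)\|\le\|f\|_\infty$ for all $f\in H^\infty(G_K)$.
\end{lemma}

\begin{proof}
The right side of \eqref{id} is affine in $w$, so it is positive on all of $K^\circ$. As above we obtain $F\in\Max(K)$ satisfying \eqref{fund}. Replacing $S$ and $F$ by $rS$ and $rF$, and letting $r\uparrow1$ at the end, we may assume that the numerical range of $F$ lies in $\Int K$. For $|z|<1$ each eigenvalue $s$ of $F+zF^*$ then has $(s,z)\in G_K$. So
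\[
\Theta(z)=f(F+zF^*,z)=\sum_k\Theta_kz^k
\]
is holomorphic on $\bD$.

We claim that $\|\Theta\|_\infty\le\|f\|_\infty$. We have $F+e^{2it}F^*=e^{it}(e^{-it}F+e^{it}F^*)$, and the bracket is holomorphic in $t$ and Hermitian for real $t$. By Rellich's theorem \cite[Theorem II.6.1]{Ka}, near any $\zeta\in\bT$ we may write $F+zF^*=\sum_js_j(z)\Pi_j(z)$. Here the $s_j$ are holomorphic, and the $\Pi_j$ are holomorphic complementary idempotents which are selfadjoint at $\zeta$. So $\Theta(z)=\sum_jf(s_j(z),z)\Pi_j(z)$, and $\limsup_{z\to\zeta}\|\Theta(z)\|\le\|f\|_\infty$. The maximum principle gives the claim.

Next,
\begin{equation}\label{inter}
Df(S,P)=\sum_k\Theta_kDP^k,
\end{equation}
where the series converges since $P$ has spectral radius less than $1$. This is true for $f=1$. It is preserved on multiplying $f$ by $p$, and by \eqref{fund} also on multiplying by $s$. So it holds for polynomials. Being the interior of a polynomially convex compact set, $G_K$ is a Runge domain. Locally uniform approximation therefore gives \eqref{inter} in general.

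Finally, $Jx=(DP^nx)_{n\ge0}$ is an isometry into $\ell^2(\cD)$. By \eqref{inter}, $(Jf(S,P)x)_n=\sum_k\Theta_k(Jx)_{n+k}$. The right side is a Toeplitz operator of norm at most $\|\Theta\|_\infty$ applied to $Jx$.
\end{proof}

\begin{prop}\label{ineq}
No $G_K$ is biholomorphic to the bidisc. If $G_K$ and $G_{K'}$ are biholomorphic, then $K$ and $K'$ are projectively equivalent.
\end{prop}

\begin{proof}
We compute the Carath\'eodory norm at a point $q\in G_K$. Translating $K$, we may assume that $q=(0,p_0)$. For a tangent vector $v$, apply Lemma \ref{hinf} to the pair $\left[\begin{smallmatrix}q&0\\v&q\end{smallmatrix}\right]$. Its image under $f:G_K\to\bD$ is a contraction exactly when $|df(q)v|\le1-|f(q)|^2$. So the norm of $v$ is
\[
\max_{w\in K^\circ}\frac{|d\Phi_w(q)v|}{1-|p_0|^2}=\max_{w\in K^\circ}\frac{|v_2+(p_0w-\bar w)v_1|}{1-|p_0|^2}.
\]
Thus the tangent space is isometric to $E(L)=\Span\{1,z\}\subset C(L)$, where $L$ is an invertible real linear image of $K^\circ$. The extreme points of the dual ball are the unimodular multiples of the evaluations at extreme points of $L$. There are at least three modulo $\bT$, so $E(L)\not\cong\ell^\infty_2$. This gives the first assertion.

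Let $x$ be a unit vector of $E(L)$ touched by all extreme points of the dual ball. If $x$ is constant, then $\Face(x)$ is affinely equivalent to $L$. If not, use $x$ as the coordinate $z$. The extreme points of $L$ then lie on $\bT$, and $\Face(x)$ is the convex hull of the corresponding functionals $\bar z\delta_z$. Evaluation at $1$ identifies this with the mirror image of $L$. So the normed space $E(L)$ determines $L$ up to real affine equivalence. Finally, affinely equivalent polars give linearly isomorphic dual cones, and hence projectively equivalent bodies.
\end{proof}

\subsection{Norm preserving extensions}
We use Agler's interpolation theorem \cite[Chapter 11]{AM1} in the following form. Let $\lambda_1,\dots,\lambda_m\in\bD^n$ be distinct, and let $c_1,\dots,c_m\in\bC$. Suppose that for every basis $(v_i)$ of $\bC^m$ for which the $n$ operators $v_i\mapsto\lambda_{i,j}v_i$ are contractions, the operator $v_i\mapsto c_iv_i$ is a contraction. Then some function in the closed unit ball of $H^\infty(\bD^n)$ takes each $\lambda_i$ to $c_i$.

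\begin{theorem}\label{ext}
Let $K$ be a polygon, and let $w_1,\dots,w_n$ be the vertices of $K^\circ$. Then $\Phi=(\Phi_{w_1},\dots,\Phi_{w_n})$ embeds $G_K$ as a closed complex submanifold $\cV$ of $\bD^n$. Every bounded holomorphic function on $\cV$ extends to $\bD^n$ with the same norm, but $\cV$ is not a holomorphic retract of $\bD^n$.
\end{theorem}

\begin{proof}
The level sets of $\Phi_w$ lie on complex lines through $(1/w,\bar w/w)$, and $\partial_p\Phi_w\ne0$. The $w_j$ are not on a real line, so the points $(1/w_j,\bar w_j/w_j)$ are not on a complex line. Hence $\Phi$ is a one-to-one immersion. By \eqref{id},
\[
1-|\Phi_{w_j}|^2=\frac{(1-|p|^2)(1-2\re(w_j\beta))}{|1-w_js|^2}.
\]
At a boundary point with $|p|=1$, choose $j$ with $w_js\ne1$. At one with $|p|<1$, choose $j$ with $2\re(w_j\beta)=1$; then $|1-w_js|\ge|w_j\beta|(1-|p|)>0$. In both cases $|\Phi_{w_j}|\to1$ at that point. So $\Phi$ is proper.

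Let $f\in H^\infty(G_K)$ with $\|f\|_\infty\le1$, and let $q_1,\dots,q_m\in G_K$ be distinct. Given a basis $(v_i)$ as in Agler's theorem for the points $\Phi(q_i)$, let $(S,P)$ have joint eigenvectors $v_i$ and eigenvalues $q_i$. Each $\Phi_{w_j}(S,P)$ is a contraction, so $f(S,P)$ is one by Lemma \ref{hinf}. Thus $f\circ\Phi^{-1}$ agrees on any finite subset of $\cV$ with a function in the closed unit ball of $H^\infty(\bD^n)$. Montel's theorem gives the extension.

A retract of a polydisc is biholomorphic to a polydisc \cite{HS}. So the last assertion follows from Proposition \ref{ineq}.
\end{proof}

\begin{example}\label{KZex}
Let $w_1,w_2,w_3$ be the cube roots of unity, so that $K$ is a triangle. Rotate the coordinates of $\bD^3$ by setting $z_j=w_j^2\Phi_{w_j}$. Then
\begin{equation}\label{tri}
p=w_jz_j+w_j^2(1-z_j)s,\qquad j=1,2,3.
\end{equation}
Let $\sigma_1,\sigma_2$ be the first two elementary symmetric functions of $z\in\bD^3$. The right side of \eqref{tri} is independent of $j$ if and only if
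\[
\sum_jw_j^2z_j+(3-\sigma_1)s=0,\qquad\sigma_1-s\sum_jw_jz_j=0.
\]
Since $(\sum w_j^2z_j)(\sum w_jz_j)=\sigma_1^2-3\sigma_2$, there is such an $s$ exactly when $\sigma_1=\sigma_2$. In that case define $p$ by \eqref{tri}. Then \eqref{id} gives
\[
1-|p|^2-2\re\big(w_j(s-\bar sp)\big)=(1-|z_j|^2)|1-w_js|^2.
\]
Summing over $j$ shows that $|p|<1$. If $w_js=1$, then \eqref{tri} would give $p=w_j$. So each right side is positive, and $(s,p)\in G_K$. Thus $\cV=\{z\in\bD^3:\sigma_1=\sigma_2\}$, the surface of Kosi\'nski and Zwonek.
\end{example}

{\bf Remark.} Theorems \ref{three} and \ref{dil} show that, among domains in several variables, rational dilation belongs to dimension two. We have not classified the two dimensional sets on which it holds. In particular we do not know whether such a set, if convex, must be affinely equivalent to a product of two planar sets.

\end{document}
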